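\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Dr}{\mathcal{D}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\title{Bruhat-Tits buildings and the uniqueness of\\ Drinfeld's symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a simple isotropic $p$-adic group act properly and cocompactly on a smooth connected Berkovich space. Assume either that the space is Stein, or that it contains the Bruhat-Tits building and its quotient by an arithmetic lattice is a projective variety over $\overline{\Q}_p$. We prove that the group is split of type $A$, and that the space maps properly onto a finite \'etale covering of Drinfeld's upper half-space. Thus no other simple group has an analogue of Drinfeld's space, whether inside a flag variety, inside a wonderful compactification, or elsewhere.
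\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper is about the non-archimedean counterparts of bounded symmetric domains. Such a domain plays two roles. It is a contractible space on which a semisimple Lie group acts properly and cocompactly, and it is a Stein manifold whose compact quotients are projective varieties. For a simple group $G$ over a $p$-adic field $k$, the first role is always played by the Bruhat-Tits building $\Bb(G,k)$. We ask for which groups some analytic space plays the second one.

\medskip

There is one classical example. Given an embedding $\sigma$ of $k$ into $\mathbf{C}_p$, Drinfeld's space $\Dr^r_\sigma$ is the complement in $\Pp^{r,\an}$ of the hyperplanes defined over $\sigma(k)$. It is a Stein space on which $\SL_{r+1}(k)$ acts properly and cocompactly, and it retracts onto a copy of the building \cite{Be1,Be3}. Its quotients by torsion-free uniform lattices are projective \cite{Mum,Mus}. Together with its finite \'etale coverings \cite{Dr}, it uniformizes certain Shimura varieties \cite{Ch,RZ,Va}.

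\medskip

Part of this picture is known to extend to all groups. Berkovich \cite[Chapter 5]{Be1} and R\'emy, Thuillier and Werner \cite{RTW1} embedded the building equivariantly in the analytic spaces attached to $G$ and to its flag varieties. In \cite{RTW2}, the latter authors embedded its maximal compactification in the analytic space attached to the wonderful compactification. What has been missing is a space around the building with the analytic properties of $\Dr^r_\sigma$. Van der Put and Voskuil \cite{PV} looked for one in flag varieties, using stability with respect to split tori. This gives proper quotients in some cases, but it produced no new algebraic ones. In the setting of Shimura varieties, Kottwitz \cite[\S 6]{Ko} showed that the local data with a single Newton stratum are essentially Drinfeld's; see \cite{SW} for recent work on such uniformizations. These results concern particular constructions. Drinfeld spaces and their products have remained the only known analogues of symmetric domains (see the introduction of \cite{Al}).

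\medskip

The theorem below shows that this is not a defect of the constructions. In it, $\Omega$ is not assumed to lie in an algebraic variety, to be homogeneous, or to solve a moduli problem. We call $\Omega$ \emph{holomorphically convex} if it has a proper morphism to a Stein space. We say that it \emph{contains the building} if there is a continuous $G(k)$-equivariant map $\Bb(G,k)\to\Omega$.

\bigskip

\noindent{\bf Theorem.} {\it Let $k$ be a finite extension of $\Q_p$, and let $G$ be an absolutely almost simple, simply connected $k$-group of $k$-rank $r\geqslant 1$. Let $\Omega$ be a smooth connected analytic space over $\mathbf{C}_p$ on which $G(k)$ acts continuously, properly and cocompactly.
\begin{itemize}
\item[{\rm (i)}] We have $\dim\Omega\geqslant r$. If $\dim\Omega=r$, then $G\simeq\SL_{r+1}$ and $\Omega$ is an equivariant finite \'etale covering of a Drinfeld space $\Dr^r_\sigma$.
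\item[{\rm (ii)}] If $\Omega$ is Stein, then $\dim\Omega=r$. More generally, if $\Omega$ is holomorphically convex, then $G\simeq\SL_{r+1}$ and there is a proper equivariant morphism, with connected fibers, from $\Omega$ onto a finite \'etale covering of some $\Dr^r_\sigma$.
\item[{\rm (iii)}] Assume that $\Omega$ contains the building, or is contractible. Assume also that, for one torsion-free arithmetic lattice $\Gamma$ of $G(k)$, the quotient $\Gamma\backslash\Omega$ is a projective variety defined over $\overline{\Q}_p$. Then $\Omega$ is holomorphically convex, so that {\rm (ii)} applies.
\end{itemize}}

\medskip

Part (i) is the combination of Propositions \ref{prop-map} and \ref{prop-hyperplanes}, and parts (ii) and (iii) are proved in Theorem \ref{thm-main}. Simple connectedness is no restriction, since an action can be pulled back along an isogeny. When $r\geqslant 2$, every lattice is arithmetic \cite[Chapter IX]{Ma}. As an application, Corollary \ref{cor-open} determines the open subsets of smooth projective $G$-varieties to which (ii) or (iii) applies. There are none in the wonderful compactification.

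\medskip

The theorem is a $p$-adic counterpart of \'E.~Cartan's list of Hermitian symmetric spaces, and of the non-algebraicity theorem of Griffiths, Robles and Toledo \cite{GRT}. Several ideas in the proof are borrowed. The bound on the rank of a Lie algebra of vector fields goes back to Lie; see \cite{CX} for another use of it in $p$-adic analysis. The study of a variety through its Hecke correspondences and the $L^2$ forms of a tower of coverings comes from Kazhdan \cite{Kaz}. The vanishing argument for these forms is that of Gromov \cite{Gr} and Jost--Zuo \cite{JZ}, in the form used by Deng and Wang \cite{DW}. Albanese maps of spectral coverings are used as by Katzarkov \cite{Kat}, Zuo \cite{Zu} and Eyssidieux \cite{Ey}. The argument in rank one is modelled on Cherednik's interchange of invariants \cite{Ch}.

\medskip

The paper is organized as follows. Section 1 collects general facts on continuous actions. Section 2 bounds the dimension from below and, in the case of equality, constructs an \'etale map to projective space. Section 3 shows that this map avoids the rational hyperplanes. Section 4 bounds the dimension from above when the quotient is algebraic; this is where complex Hodge theory enters. Section 5 completes the classification.

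\medskip

{\bf Convention.} The data $k$, $G$, $r$ are as in the theorem. We write $H=G(k)$ and $C=\mathbf{C}_p$, and we fix an isomorphism of fields $\iota:C\to\CC$. For an algebraic variety $X$ over $C$, we denote by $X(\CC)$ the complex variety obtained through $\iota$. Analytic spaces are Berkovich spaces over $C$ which are strictly analytic, separated and without boundary. We use freely GAGA, Kiehl's theorems on coherent sheaves, Stein factorization and the identity principle.

\section{Continuous actions on analytic spaces}

This section gathers what we need about lattices, and about the vector fields defined by a continuous action.

\medskip

The group $H$ is not compact, and its proper normal subgroups are central \cite[\S 7.2]{PR}. It has torsion-free uniform lattices \cite{BH}. Such a lattice $\Gamma$ is residually finite and Zariski dense in $G$. It acts freely and cocompactly on the contractible $r$-dimensional complex $\Bb(G,k)$, so its cohomological dimension is at most $r$. Its Euler characteristic $\chi(\Gamma)$ is non-zero \cite[\S 3]{Se}, and $H^j(\Gamma,\Q)=0$ for $0<j<r$ by the theorem of Garland and Casselman \cite[Chapter XIII]{BW}. Hence every subgroup $\Gamma'$ of finite index satisfies
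\begin{equation}\label{eq-betti}
\dim H^r(\Gamma',\Q)\geqslant |\chi(\Gamma)|\,[\Gamma:\Gamma']-1 .
\end{equation}

An action of $H$ on an analytic space is \emph{continuous} if it is continuous on the underlying topological space, and if each affinoid domain $V$ has an open stabilizer acting continuously on the Banach algebra $\Oo(V)$; compare \cite[\S\S 6--7]{Be2}. Actions induced by algebraic actions are continuous. We call \emph{$G$-domain} a connected normal analytic space with a continuous, proper and cocompact action of $H$. If $\Omega$ is a $G$-domain and $\Gamma$ is a torsion-free uniform lattice, then $\Gamma\backslash\Omega$ is a proper analytic space and $\Omega\to\Gamma\backslash\Omega$ is a topological covering.

\medskip

Let $V$ be an affinoid domain in a $G$-domain $\Omega$. Give $\Oo(V)$ the residue norm coming from a presentation by a Tate algebra. An automorphism which moves each generator by at most $\varepsilon<1$ is at distance at most $\varepsilon$ from the identity in operator norm. The stabilizer of $V$ therefore maps continuously to the Banach Lie group $\GL(\Oo(V))$, and this homomorphism is $\Q_p$-analytic \cite[III, \S 8.1]{Bou}. Differentiating, we obtain an $H$-equivariant action on $\Omega$, by vector fields, of the semisimple Lie algebra
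\[\g=\mathrm{Lie}_{\Q_p}(H)\otimes_{\Q_p}C=\bigoplus_{\sigma:k\to C}\g_\sigma,\qquad \g_\sigma=\mathrm{Lie}(G)\otimes_{k,\sigma}C .\]
On each $V$, a small open subgroup of $H$ acts by the exponentials of these vector fields. In particular, they are tangent to every reduced $H$-stable closed analytic subspace.

\begin{Lemma}\label{lem-nontrivial}
If $V$ is a non-empty affinoid domain in a $G$-domain $\Omega$, then $\g$ acts non-trivially on $\Oo(V)$.
\end{Lemma}

\begin{proof}
Otherwise an open subgroup of $H$ acts trivially on $V$, hence on the irreducible space $\Omega$. The kernel of the action is then open and normal, so it is $H$. This contradicts properness.
\end{proof}

\begin{Lemma}\label{lem-descent}
Let $\Omega$ be a $G$-domain and let $\pi:\Omega\to\Omega^\flat$ be a proper morphism with $\pi_*\Oo_\Omega=\Oo_{\Omega^\flat}$. Assume that $\Omega^\flat$ has no compact analytic subset of positive dimension. Then the action of $H$ descends to $\Omega^\flat$ and makes it a $G$-domain.
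\end{Lemma}

\begin{proof}
For $h\in H$, let $Z$ be the reduced image of the proper morphism $(\pi,\pi h):\Omega\to\Omega^\flat\times\Omega^\flat$. The fibers of $\pi$ over $C$-points are compact and connected, so $\pi h$ contracts them. Hence the first projection $Z\to\Omega^\flat$ is finite. The direct image of $\Oo_Z$ lies between $\Oo_{\Omega^\flat}$ and $\pi_*\Oo_\Omega$, so this projection is an isomorphism. Thus $h$ descends.

If $V\subset\Omega^\flat$ is affinoid, then $\pi^{-1}(V)$ is a finite union of affinoid domains and $\Oo(V)=\Oo(\pi^{-1}(V))$. So $V$ has an open stabilizer, acting continuously on $\Oo(V)$. The space $\Omega^\flat$ is normal and connected because $\Omega$ is. The topological properties of the action pass to $\Omega^\flat$ because $\pi$ is proper and surjective.
\end{proof}

\section{Construction of the developing map}

Our aim in this section is to show that the $G$-domains of smallest possible dimension are locally modelled on projective space. For an embedding $\sigma:k\to C$, we write $\Pp^r_\sigma$ for the space $\Pp^{r,\an}$ on which $\SL_{r+1}(k)$ acts through $\sigma$.

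\begin{Prop}\label{prop-map}
Every $G$-domain $\Omega$ has dimension at least $r$. If $\dim\Omega=r$, then $\Omega$ is smooth, and there are an isomorphism $G\simeq\SL_{r+1}$, an embedding $\sigma$ and an equivariant \'etale morphism $\varphi:\Omega\to\Pp^r_\sigma$.
\end{Prop}

The proof rests on the following classical fact.

\begin{Lemma}\label{lem-lie}
In a simple Lie algebra of rank $n$ over $C$, a proper subalgebra has codimension at least $n$. Equality holds only for the stabilizer of a line or of a hyperplane in $\mathfrak{sl}_{n+1}$.
\end{Lemma}

\begin{proof}
We may assume that the subalgebra is maximal. It is then parabolic, or it is the Lie algebra of a reductive subgroup \cite[VIII, \S 10]{Bou}. In the first case, its codimension is the number of positive roots involving a certain simple root $\alpha$. The paths starting at $\alpha$ in the Dynkin diagram give $n$ such roots. There are others, unless $\alpha$ is an end vertex of a diagram of type $A_n$.

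In the second case, the homogeneous space is affine, so it is a closed orbit in a representation without trivial summand. The boundary of its projective closure has smaller dimension and contains a flag variety of positive dimension. By the first case, the codimension exceeds $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-map}]
1) The lower bound. By Lemma \ref{lem-nontrivial}, some summand $\g_\sigma$ acts non-trivially. Let $n\geqslant r$ be its rank. At a smooth $C$-point $x$, the elements of $\g_\sigma$ vanishing at $x$ form a subalgebra $\g_x$ of codimension at most $\dim\Omega$, and $\g_x\neq\g_\sigma$ for some $x$. Lemma \ref{lem-lie} gives $\dim\Omega\geqslant n\geqslant r$.

\medskip

2) The map on an open subset. Assume that $\dim\Omega=r$. Then $n=r$, so $G$ is split, and it is of type $A_r$ by Lemma \ref{lem-lie}. Let $\Omega^\circ$ be the set of smooth points where $\g_\sigma$ spans the tangent space. It is non-empty and Zariski open, hence connected. The rule $x\mapsto\g_x$ defines an equivariant morphism from $\Omega^\circ$ to the variety of stabilizers of lines, or to that of stabilizers of hyperplanes. After a suitable choice of the isomorphism $G\simeq\SL_{r+1}$, this is a morphism $\Omega^\circ\to\Pp^r_\sigma$.

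\medskip

3) Extension. Let $\mathfrak{p}_z\subset\g_\sigma$ be the stabilizer of $z\in\Pp^r_\sigma$. The pairs $(x,z)$ such that all vector fields of $\mathfrak{p}_z$ vanish at $x$ form a closed analytic subset of $\Omega\times\Pp^r_\sigma$. Over $\Omega^\circ$, it is the graph of the morphism just defined. Let $\Omega'$ be the reduced irreducible component containing this graph. It is $H$-stable of dimension $r$, and $\Omega'\to\Omega$ is proper and bimeromorphic.

Let $W\subset\Omega'$ be a non-empty $H$-stable closed analytic subset. Since $\g_\sigma$ is tangent to $W$, the tangent space of $W$ at a smooth $C$-point maps onto that of $\Pp^r_\sigma$. Thus $\dim W\geqslant r$ and $W=\Omega'$. It follows that the singular locus of $\Omega'$ is empty, and so is the set of points which are not isolated in their fiber over $\Omega$. Hence $\Omega'\to\Omega$ is finite, and it is an isomorphism because $\Omega$ is normal. The second projection $\varphi:\Omega\to\Pp^r_\sigma$ has everywhere surjective differential, so it is \'etale.
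\end{proof}

\section{Rational hyperplanes at infinity}

We now describe the image of the developing map. Throughout the section $G=\SL_{r+1}$, the space $\Omega$ is a smooth $G$-domain, and $\varphi:\Omega\to\Pp^r_\sigma$ is \'etale and equivariant.

\begin{Prop}\label{prop-hyperplanes}
The image of $\varphi$ is $\Dr^r_\sigma$, and $\varphi:\Omega\to\Dr^r_\sigma$ is a finite \'etale covering.
\end{Prop}

The point is that $\varphi$ avoids the rational hyperplanes. The reason is geometric when $r\geqslant 2$ and arithmetic when $r=1$.

\begin{Lemma}\label{lem-higher}
If $r\geqslant 2$, then $\varphi^{-1}(\xi)$ is empty for every $k$-rational hyperplane $\xi$.
\end{Lemma}

\begin{proof}
(Step 1) Suppose that the smooth hypersurface $\varphi^{-1}(\xi)$ has a connected component $Y$. We show that $Y$ is compact. The stabilizer of $\xi$ in $H$ is $Q=U\rtimes\GL_r(k)$. Here $U\simeq k^r$ acts trivially on $\xi$, and $g\in\GL_r(k)$ acts on $U$ by $\det(g)g$. As $Q$ is cocompact in $H$, it acts cocompactly on $\varphi^{-1}(\xi)$. A compact set meets only finitely many components, so the stabilizer $Q_Y$ of $Y$, which is open in $Q$, acts properly and cocompactly on $Y$. Since $Y$ is connected, $Q_Y$ is compactly generated.

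Let $N$ be the group of elements of $U\cap Q_Y$ acting trivially on $Y$. It is normal in $Q_Y$, and it is compact by properness. It is also open in $U$. Indeed, choose an affinoid domain $V\subset Y$ which $\varphi$ embeds in $\xi$. An element of $U$ which preserves $V$ acts trivially on $V$, hence on $Y$.

So $Q_Y$ normalizes a compact open subgroup of $k^r$. The map $g\mapsto\det(g)g$ is proper, so the image of $Q_Y$ in $\GL_r(k)$ is a compact open subgroup. Therefore $U\cap Q_Y$ is cocompact in $Q_Y$, and thus compactly generated. A compactly generated closed subgroup of $k^r$ is compact. Hence $Q_Y$ is compact, and so is $Y$.

\medskip

(Step 2) The map $Y\to\xi\simeq\Pp^{r-1}$ is now finite \'etale, hence an isomorphism. By residual finiteness, we can choose a torsion-free uniform lattice $\Gamma$ such that $Y$ embeds in $X=\Gamma\backslash\Omega$. Its image is a divisor $D\simeq\Pp^{r-1}$ with normal bundle $\Oo(1)$. Consider the exact sequences
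\[0\to\Oo_X((m-1)D)\to\Oo_X(mD)\to\Oo_D(m)\to 0\qquad(m\geqslant 1).\]
Since $H^1(D,\Oo(m))=0$, the finite numbers $h^1(X,\Oo(mD))$ are non-increasing, hence eventually constant. So $H^0(X,\Oo(mD))\to H^0(D,\Oo(m))$ is onto for large $m$. We obtain a non-constant $\Gamma$-invariant meromorphic function $f$ on $\Omega$ which, near $Y$, is a section of $\Oo(mY)$.

The map $\varphi$ identifies the infinitesimal neighborhoods of $Y$ with those of $\xi$. As $r\geqslant 2$, the sheaf $\Oo(m-j)$ on $\Pp^r$ has no $H^0$ and no $H^1$ for $j>m$. Hence there is $R\in H^0(\Pp^r,\Oo(m\xi))$ such that $f-R\circ\varphi$ vanishes to infinite order along $Y$. Then $f=R\circ\varphi$ on $\Omega$. The rational function $R$ is therefore invariant under the Zariski dense group $\sigma(\Gamma)$, so it is constant. This is a contradiction.
\end{proof}

\begin{Lemma}\label{lem-rankone}
If $r=1$, then $\varphi(\Omega)$ does not meet $\Pp^1(k)$.
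\end{Lemma}

\begin{proof}
Suppose that it does. Being open and $H$-stable, $\varphi(\Omega)$ contains $\infty$ and a neighborhood of $0$. Using diagonal matrices, we see that it contains every $C$-point.

\medskip

(Step 1) By weak approximation and Krasner's lemma, there is a totally real number field $F$ \emph{of even degree} with a place $v$ such that $F_v=k$. Let $B$ be the quaternion algebra over $F$ ramified exactly at the real places. Its group $B^1$ of elements of norm one embeds in $\SL_2(k)$, and it contains and commensurates a torsion-free uniform lattice $\Gamma$.

The smooth proper curve $X=\Gamma\backslash\Omega$ is projective. Its genus is at least $2$, because it has non-abelian Galois \'etale coverings. Write $X(\CC)=\Pi\backslash\mathbb{H}$, where $\mathbb{H}$ is the Poincar\'e half-plane.

Each $\lambda\in B^1$ gives two finite \'etale maps from $(\Gamma\cap\lambda^{-1}\Gamma\lambda)\backslash\Omega$ to $X$, induced by $x\mapsto x$ and $x\mapsto\lambda x$. They are algebraic. Assume that $\lambda$ fixes a $C$-point $x$ of $\Omega$, with derivative $\nu$. Then the two maps agree at the image of $x$, and their differentials there differ by the factor $\nu$. Lifting this correspondence to $\mathbb{H}$, we find in the commensurator of $\Pi$ an element with a fixed point and derivative $\iota(\nu)$.

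\medskip

(Step 2) Let $E$ be any totally imaginary quadratic extension of $F$. It embeds in $B$. The norm one torus $T$ of $E/F$ fixes a $C$-point $z$ of $\Pp^1$. An element $\lambda\in T(F)\subset E^\times$ has derivative $\tau(\lambda^2)$ at $z$, for some embedding $\tau:E\to C$ extending $\sigma|_F$. Choose $x\in\varphi^{-1}(z)$. This fiber is discrete, so an open subgroup of $T(k)$ fixes $x$.

By weak approximation for $T$, this open subgroup contains an element $\lambda\in T(F)$ of infinite order such that $\lambda^2+\lambda^{-2}$ takes pairwise distinct values at the real places of $F$. Then $\Q(\lambda^2+\lambda^{-2})=F$ and $F(\lambda^2)=E$. By Step 1, the commensurator of $\Pi$ contains a rotation of infinite order with derivative $\nu_E=\iota\tau(\lambda^2)$.

\medskip

(Step 3) In particular this commensurator is not discrete, so $\Pi$ is arithmetic \cite[Chapter IX]{Ma}. Thus there are a totally real field $F'\subset\mathbb{R}$ and a quaternion algebra $B'$ over $F'$, split at exactly one real place, such that the commensurator lies in $B'^\times/F'^\times$ \cite[\S\S 8.3--8.4]{MR}. Let $b\in B'^\times$ represent the rotation of Step 2. Then
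\[\nu_E+\nu_E^{-1}+2=\mathrm{Trd}(b)^2/\mathrm{Nrd}(b)\in F'\qquad\text{and}\qquad F'(b)\simeq F'(\nu_E).\]
Hence $\iota\sigma$ embeds $F$ in $F'$, and $E\otimes_FF'$ embeds in $B'$.

This holds for every $E$. Given a finite place of $F'$, we can choose $E$ split at the place of $F$ below it. Therefore $B'$ is split at all finite places, and it is ramified at exactly $[F':\Q]-1$ places. This number is odd, since $[F:\Q]$ is even and divides $[F':\Q]$. This contradicts Hilbert reciprocity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-hyperplanes}]
By the two lemmas, $\varphi$ takes its values in $\Dr^r_\sigma$. The action of $H$ is cocompact on $\Omega$ and proper on $\Dr^r_\sigma$, so the preimage of a compact subset of $\Dr^r_\sigma$ is compact. Being \'etale, $\varphi$ is then finite. It is surjective because $\Dr^r_\sigma$ is connected.
\end{proof}

\section{Algebraic quotients}

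In this section, $\Omega$ is a smooth $G$-domain and $\Gamma$ is a torsion-free arithmetic lattice such that $X=\Gamma\backslash\Omega$ is a projective variety defined over $\overline{\Q}_p$. We write $|X|$ for the topological space underlying $X^\an$, and we assume the following.
\begin{itemize}
\item[($*$)] For every subgroup $\Gamma'\subset\Gamma$ of finite index, the map $H^r(\Gamma',\Q)\to H^r(|\Gamma'\backslash\Omega|,\Q)$ is injective.
\end{itemize}
If $\Omega$ contains the building, then restriction to $\Gamma'\backslash\Bb(G,k)$ gives a left inverse to this map. If $H^j(|\Omega|,\Q)=0$ for $0<j<r$, then ($*$) follows from the Cartan--Leray spectral sequence. So ($*$) holds under either topological assumption of part (iii) of the theorem, and it is automatic for $r=1$.

\begin{Prop}\label{prop-algebraic}
There are a $G$-domain $\Omega^\flat$ of dimension at most $r$ and a proper surjective equivariant morphism $\Omega\to\Omega^\flat$ with connected fibers.
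\end{Prop}

The proof occupies the whole section. We construct $\Omega^\flat$ from a Shafarevich morphism. We then produce an $L^2$ holomorphic $r$-form on an infinite covering of $X(\CC)$, and show that no such form exists if $\dim\Omega^\flat>r$.

\medskip

That $\Gamma$ is arithmetic means that there are a number field $F$, a place $v$ with $F_v=k$, and an $F$-form $\mathbf{G}$ of $G$, compact at the archimedean places, such that $\Gamma$ is commensurable with the group of points of $\mathbf{G}$ integral outside $v$. The group $\Lambda=\mathbf{G}(F)$ commensurates $\Gamma$, and it is dense in $H$ by weak approximation. We are free to replace $\Gamma$ by a subgroup of finite index, so we assume that $\Gamma\subset\Lambda$.

Fix a finite place $w\neq v$. The adjoint representation embeds $\Gamma$ as a bounded subgroup of $\GL_N(F_w)$, where $N=\dim G$. Let $\overline\Gamma$ be its closure. Shrinking $\Gamma$ again, we assume that $\overline\Gamma$ is torsion-free. Let $(\Gamma_i)$ be the sequence of principal congruence subgroups of $\Gamma$ for an invariant lattice in $F_w^N$, and put $X_i=\Gamma_i\backslash\Omega$. These are connected Galois \'etale coverings of $X$. They are algebraic, and they define a homomorphism with dense image
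\[\rho:\Pi=\pi_1(X(\CC))\longrightarrow\overline\Gamma\subset\GL_N(F_w).\]
The Zariski closure of $\rho(\Pi)$ is the adjoint group of $\mathbf{G}$ over $F_w$, which is absolutely simple. In particular $\rho$ is absolutely irreducible, with trivial determinant. We denote by $M\to X(\CC)$ the Galois covering attached to $\ker\rho$.

\medskip

By \cite[Th\'eor\`eme 1]{CCE} (see also \cite[Theorem A]{DY}), a representation with torsion-free image and semisimple Zariski closure has a Shafarevich morphism. This is a surjective morphism $\sh:X\to S$, with connected fibers, onto a normal projective variety, with the following property. If $Z$ is a connected compact complex space mapping to $X(\CC)$, then $\sh$ contracts the image of $Z$ if and only if $\rho$ is trivial on $\pi_1(Z)$. We regard $\sh$ as a morphism over $C$ by means of $\iota$.

\begin{Lemma}\label{lem-flat}
The covering $\Omega\to X^\an$ is the pull-back of a topological covering $\Omega^\flat\to S^\an$. The space $\Omega^\flat$ is a $G$-domain, and $\pi:\Omega\to\Omega^\flat$ is equivariant.
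\end{Lemma}

\begin{proof}
The covering $X_i(\CC)\to X(\CC)$ is trivial over each fiber of $\sh$, so it is the pull-back of a finite \'etale covering of $S$. Let $s\in S^\an$, and let $\bar s$ be a geometric point over $s$. All the $X_i$ are split over the connected fiber $X_{\bar s}$. Since $\bigcap\Gamma_i=1$, the connected components of $\Omega_{\bar s}$ have trivial stabilizers in $\Gamma$, so they are compact. The Galois quotient map $\Omega_{\bar s}\to\Omega_s$ is open and closed. Hence the components of $\Omega_s$ are compact too, and their stabilizers are finite, so trivial.

Thus $\Omega\to X^\an$ is trivial over $\sh^{-1}(s)$, and by properness it is trivial over the preimage of a neighborhood of $s$. As the fibers of $\sh$ are connected, the covering descends to $S^\an$. The resulting morphism $\pi$ is proper and satisfies $\pi_*\Oo=\Oo$.

Let $\widetilde Z\subset\Omega$ be a compact irreducible analytic subset. Its image is an algebraic subvariety $Z$ of $X$. The normalization of $\widetilde Z$ is a compact component of the covering induced by $\Omega$ on the normalization of $Z$. This covering is therefore trivial, and so are those induced by the $X_i$. Hence $\sh$ contracts $Z$, and $\pi$ contracts $\widetilde Z$. As $\pi$ is proper and surjective, $\Omega^\flat$ has no compact analytic subset of positive dimension, and Lemma \ref{lem-descent} applies.
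\end{proof}

We fix a K\"ahler form $\omega$ on $X(\CC)$ and pull it back to all coverings.

\begin{Lemma}\label{lem-form}
There is a non-zero closed holomorphic $r$-form on $M$ which is square integrable.
\end{Lemma}

\begin{proof}
The variety $X_i$ is defined over a finite extension of $\Q_p$. By \cite[Theorem 1.1]{Be4}, the space $H^r(|X_i|,\Q_p)$ embeds in the $p$-adic \'etale cohomology of $X_i$ as a subspace on which the Galois group acts through a finite quotient. By the Hodge--Tate decomposition \cite{Fa}, such a subspace has dimension at most $h^r(X_i,\Oo)$. Hodge symmetry, ($*$) and \eqref{eq-betti} give a constant $c>0$ such that
\[h^{r,0}(X_i(\CC))\geqslant c\,[\Gamma:\Gamma_i]\qquad\text{for all large }i.\]

Let $(\alpha_j)$ be an orthonormal basis of the holomorphic $r$-forms on $X_i(\CC)$. The integral of $\sum|\alpha_j|^2$ is $h^{r,0}(X_i(\CC))$, so the maximum of this function is bounded below independently of $i$. The fibers of the bundle of $r$-forms have fixed dimension. Hence there are $c'>0$, forms $\beta_i$ of $L^2$ norm one and points $x_i\in X_i(\CC)$ with $|\beta_i(x_i)|\geqslant c'$. After applying a deck transformation, we may assume that $x_i$ lies in the image of a fixed compact subset of $M$.

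Every compact subset of $M$ embeds in $X_i(\CC)$ for large $i$. By Montel's theorem, a subsequence of the pull-backs of the $\beta_i$ to $M$ converges locally uniformly. The limit is non-zero and closed, and its $L^2$ norm is at most one.
\end{proof}

The vanishing theorem of \cite{DW} concerns universal coverings, so it does not apply to this form. We use the action of $H$ to obtain the control that we need on $M$ itself.

\medskip

By a \emph{multivalued form} on $X$ we mean a polynomial $P=t^m+a_1t^{m-1}+\dots+a_m$, with $a_j\in H^0(X,\mathrm{Sym}^j\Omega^1_X)$, which has the following property. There is a surjective, generically finite morphism $Y\to X$ from a smooth connected projective variety on which $P$ becomes $\prod_j(t-\eta_j)$, with $\eta_j\in H^0(Y,\Omega^1_Y)$.

Let $L$ be either $\CC$ or a non-archimedean local field of characteristic zero, and let $\varrho:\Pi\to\GL_N(L)$ have connected semisimple Zariski closure. The theory of harmonic maps attaches to $\varrho$ a multivalued form $P_\varrho$. It depends only on the isomorphism class of $\varrho$, and it is compatible with pull-back by finite \'etale maps. We use the following two properties.
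\begin{itemize}
\item If $L=\CC$, then $P_\varrho$ is the characteristic polynomial of the Higgs field $\theta$ of the harmonic bundle attached to $\varrho$ \cite{Co,Si}.
\item If $L$ is non-archimedean, then $P_\varrho$ comes from the $(1,0)$-part of the differential of a $\varrho$-equivariant pluriharmonic map to a building \cite{GS,Kat,Zu}; it does not depend on the choice of this map \cite{DM}. If the $\eta_j$ vanish on a smooth connected closed subvariety $\Phi\subset Y$, then $\varrho$ is bounded on $\pi_1(\Phi(\CC))$. This is the basic property of the Katzarkov--Eyssidieux reduction; see \cite{Ey}, \cite{CDY} and \cite[\S 3]{DW}.
\end{itemize}

\begin{Lemma}\label{lem-leaves}
Let $P$ be a multivalued form on $X$ whose pull-back to $\Omega$ is $\Lambda$-invariant, and let $Y$ and $\eta_j$ be as above. There is a morphism $b:Y\to A$ to an abelian variety such that:
\begin{itemize}
\item[{\rm (i)}] each $\eta_j$ is the pull-back of an invariant form on $A$;
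\item[{\rm (ii)}] if $\Phi$ is a general fiber of the Stein factorization of $b$, then $\rho(\pi_1(\Phi(\CC)))$ is Zariski dense in $\rho(\Pi)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $a:Y\to\mathrm{Alb}(Y)$ be the Albanese map, and view the $\eta_j$ as forms on $\mathrm{Alb}(Y)$. Let $A_0$ be the largest abelian subvariety on which they all vanish. Put $A=\mathrm{Alb}(Y)/A_0$, and let $b$ be the induced map. Then (i) holds.

Choose a small closed polydisc $D\subset\Omega$ over a general point of $X$, and an embedding $s:D\to Y^\an$ over $X^\an$. Let $H_0$ be an open subgroup of $H$ preserving $D$. The elements of $\Lambda\cap H_0$ permute the roots $s^*\eta_j$ of $P|_D$. By continuity, after shrinking $H_0$, they fix each root.

Let $\lambda\in\Lambda\cap H_0$. Put $X_\lambda=(\Gamma\cap\lambda^{-1}\Gamma\lambda)\backslash\Omega$, and let $p_1,p_2:X_\lambda\to X$ be the finite \'etale maps induced by $x\mapsto x$ and $x\mapsto\lambda x$. The map $x\mapsto(s(x),x,s(\lambda x))$ identifies $D$ with an affinoid domain in an irreducible component $W$ of the projective scheme $Y\times_{X,p_1}X_\lambda\times_{p_2,X}Y$. Consider the difference $W\to\mathrm{Alb}(Y)$ of the two maps induced by $a$. It pulls each $\eta_j$ back to zero on $D$, hence on the smooth locus of $W$. The $\eta_j$ therefore vanish on the abelian subvariety generated by the differences of points of its image. So this image lies in a translate of $A_0$. In other words, $b\circ s\circ\lambda$ and $b\circ s$ differ by a translation of $A$.

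It follows that, for every invariant $1$-form on $A$, its pull-back $\vartheta$ to $D$ is fixed by $\Lambda\cap H_0$, hence by $H_0$. Thus its Lie derivatives along $\g$ vanish. Since $\vartheta$ is closed, Cartan's formula shows that $\vartheta(u)$ is constant for each $u\in\g$. Consequently
\[\vartheta([u,u'])=u(\vartheta(u'))-(\mathcal{L}_u\vartheta)(u')=0\qquad(u,u'\in\g).\]
As $\g=[\g,\g]$, all vector fields of $\g$ are tangent to the fibers of $b\circ s$.

If $\sh$ contracted the image of a general $\Phi$, then $\g$ would be tangent on $D$ to the fibers of $\pi$. It would then act trivially on an affinoid domain of $\Omega^\flat$, which Lemma \ref{lem-nontrivial} forbids. Hence $\rho(\pi_1(\Phi(\CC)))$ is infinite. This group is normal in $\rho(\pi_1(Y(\CC)))$, which has finite index in $\rho(\Pi)$. The Zariski closure of $\rho(\Pi)$ is connected and simple, so (ii) follows.
\end{proof}

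Let $E\subset F_w$ be the finitely generated field generated by the matrix entries of $\rho(\Pi)$. For an embedding $\tau$ of $E$ into a local field, we write $\rho_\tau$ for the resulting representation.

\begin{Lemma}\label{lem-integral}
If $\tau$ is non-archimedean, then $\rho_\tau$ is bounded. If $\tau$ is an embedding into $\CC$, then the Higgs field $\theta$ of $\rho_\tau$ is nilpotent: $\theta(u)$ is nilpotent for every tangent vector $u$.
\end{Lemma}

\begin{proof}
Let $\lambda\in\Lambda$. The local systems $p_1^*\rho$ and $p_2^*\rho$ on $X_\lambda(\CC)$ come from the representations $\gamma\mapsto\mathrm{Ad}(\gamma)$ and $\gamma\mapsto\mathrm{Ad}(\lambda\gamma\lambda^{-1})$ of $\Gamma\cap\lambda^{-1}\Gamma\lambda$. They are isomorphic over $F_w$, hence over $E$. So $p_1^*P_{\rho_\tau}=p_2^*P_{\rho_\tau}$, which means that $P_{\rho_\tau}$ is $\lambda$-invariant on $\Omega$. We apply Lemma \ref{lem-leaves} to it. The $\eta_j$ vanish on $\Phi$, and $\rho_\tau$ is absolutely irreducible on $\pi_1(\Phi(\CC))$.

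\medskip

Assume that $\tau$ takes values in a non-archimedean local field $L$. Then $\rho_\tau(\pi_1(\Phi(\CC)))$ is bounded, so by Burnside's theorem it spans an order in $\mathrm{M}_N(L)$. This order is normalized by $\rho_\tau(\pi_1(Y(\CC)))$. The normalizer of an order in $\SL_N(L)$ is bounded, so $\rho_\tau$ is bounded.

\medskip

Assume that $\tau$ takes values in $\CC$, and pull the Higgs bundle $(\mathcal{E},\theta)$ back to $Y$. Its restriction to $\Phi$ corresponds to an irreducible local system, so it is stable and its endomorphisms are scalars. Let $\xi$ be a tangent vector to the base of the Stein factorization of $b$, at the point below $\Phi$. Lift it locally to holomorphic sections $u$ of $T_Y|_\Phi$.

By Lemma \ref{lem-leaves} (i), the eigenvalues $\eta_j(u)$ of $\theta(u)$ are constant along $\Phi$. So the semisimple part of $\theta(u)$ is a polynomial in $\theta(u)$ with constant coefficients. Changing the lift adds to $\theta(u)$ a nilpotent endomorphism commuting with it, and this leaves the semisimple part unchanged. These semisimple parts therefore glue to an endomorphism of $(\mathcal{E},\theta)|_\Phi$. It is a scalar, and its trace is zero because $\det\rho=1$. Hence $\eta_j(u)=0$. As $\Phi$ is general and $\xi$ is arbitrary, all the $\eta_j$ are zero.
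\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-algebraic}]
By Lemma \ref{lem-flat}, it remains to prove that $\dim S\leqslant r$.

\medskip

1) Discreteness. An element of $E$ which is not an algebraic integer has absolute value greater than one under some embedding of $E$ into a non-archimedean local field. By Lemma \ref{lem-integral}, the traces of $\rho$ are therefore algebraic integers. They generate a number field $E_0\subset E$. Extend each embedding $E_0\to\CC$ to an embedding $\tau:E\to\CC$, and let $\rho_\infty$ be the direct sum of the corresponding $\rho_\tau$.

Choose $\gamma_1,\dots,\gamma_{N^2}\in\Pi$ whose images form a basis of $\mathrm{M}_N(E)$. The matrix $\rho(\gamma)$ is determined by the integers $\mathrm{tr}\,\rho(\gamma\gamma_j)$ of $E_0$. If $\rho_\infty(\gamma)$ stays in a compact set, then all their conjugates are bounded, which leaves finitely many possibilities. Thus $\rho_\infty$ has discrete image, and its kernel is $\ker\rho$.

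\medskip

2) The harmonic map. The harmonic metric of $\rho_\infty$ is an equivariant pluriharmonic map $f$ from $M$ to a product $\mathcal{N}$ of copies of $\SL_N(\CC)/\mathrm{SU}(N)$. It is Lipschitz, and it is proper by 1). Let $\theta$ be the Higgs field of $\rho_\infty$. Up to a non-zero constant, $df(u)$ is the Hermitian endomorphism $\theta(u)+\theta(u)^*$. A nilpotent skew-Hermitian endomorphism is zero, so Lemma \ref{lem-integral} gives $\ker df=\ker\theta$. In particular $\ker df$ is a complex subspace at each point.

Let $m$ be the maximal rank of $df$. By Sard's theorem in the form \cite[3.4.3]{Fe}, the image of the set where the rank is less than $m$ has $m$-dimensional Hausdorff measure zero. So, for almost every point $x$ where the rank is $m$, the rank is $m$ along the whole fiber of $f$ through $x$. This fiber is then a compact complex submanifold of $M$, and $\sh$ contracts its components. Hence $\ker\theta\subset\ker d(\sh)$ at $x$. It follows that the linear map $u\mapsto\theta(u)$ has rank at least $\dim S$ on a non-empty open subset of $M$.

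\medskip

3) Vanishing. Suppose that $\dim S>r$, and put $d=\dim X$. Fix $o\in\mathcal{N}$ and let $\psi=\mathrm{dist}(f,o)^2$. Since $\mathcal{N}$ is non-positively curved and $f$ is pluriharmonic, the Levi form of the smooth function $\psi$ at $u$ is at least a positive constant times $|\theta(u)|^2$. Thus $dd^c\psi$ is semipositive, and its rank exceeds $r$ on a non-empty open set. Moreover $|d\psi|$ grows at most linearly with the distance $\delta$ to a base point of $M$.

Let $\alpha$ be the form of Lemma \ref{lem-form}, and put $\Xi=i^{r^2}\alpha\wedge\overline\alpha\wedge\omega^{d-r-1}$. This is a closed positive form. Choose cut-off functions $0\leqslant\chi_R\leqslant 1$, equal to $1$ where $\delta\leqslant R$ and to $0$ where $\delta\geqslant 2R$, with $|d\chi_R|=O(1/R)$. By Stokes' formula,
\[\int_M\chi_R\,dd^c\psi\wedge\Xi=-\int_Md\chi_R\wedge d^c\psi\wedge\Xi=O\Bigl(\int_{\delta\geqslant R}|\alpha|^2\Bigr).\]
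The right-hand side tends to zero, so the non-negative form $dd^c\psi\wedge\Xi$ vanishes identically.

At a given point, take a unitary frame diagonalizing $dd^c\psi$, with eigenvalues $\mu_j\geqslant 0$. We obtain
\[\sum_{|I|=r}|\alpha_I|^2\sum_{j\notin I}\mu_j=0.\]
Where more than $r$ of the $\mu_j$ are positive, this forces $\alpha=0$. So $\alpha$ vanishes on a non-empty open set, hence everywhere. This contradiction proves that $\dim S\leqslant r$.
\end{proof}

\section{Equivariant classification}

We can now put the lower and upper bounds together, and prove the remaining parts of the theorem of the introduction.

\begin{Thm}\label{thm-main}
Let $\Omega$ be a smooth $G$-domain. Assume that it is holomorphically convex, or that it satisfies the hypotheses of Section 4. Then $G\simeq\SL_{r+1}$, and there are equivariant morphisms
\[\Omega\longrightarrow\Omega^\flat\longrightarrow\Dr^r_\sigma,\]
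the first proper and surjective with connected fibers, the second finite \'etale. In particular $\Omega$ is holomorphically convex. If $\Omega$ is Stein, then $\Omega=\Omega^\flat$.
\end{Thm}

\begin{proof}
By Propositions \ref{prop-map} and \ref{prop-hyperplanes}, it suffices to find the first morphism, with $\Omega^\flat$ a $G$-domain of dimension at most $r$. Under the hypotheses of Section 4, this is Proposition \ref{prop-algebraic}.

Assume that $\Omega$ is holomorphically convex. The Stein factorization of a proper morphism to a Stein space gives $\pi:\Omega\to\Omega^\flat$ with $\pi_*\Oo=\Oo$ and $\Omega^\flat$ Stein. If $\Omega$ is itself Stein, we take the identity. By Lemma \ref{lem-descent}, $\Omega^\flat$ is a $G$-domain. Let $d$ be its dimension, let $\Gamma$ be a torsion-free uniform lattice, and put $X=\Gamma\backslash\Omega^\flat$.

Choose a resolution of singularities $\mu:X'\to X$ \cite{Te}. Serre duality \cite{Bey} gives $H^d(X',\Omega^d_{X'})\neq 0$. For $q\geqslant 1$, the support of $R^q\mu_*\Omega^d_{X'}$ has dimension less than $d-q$. By the Leray spectral sequence, the coherent sheaf $\mathcal{F}=\mu_*\Omega^d_{X'}$ therefore satisfies $H^d(X,\mathcal{F})\neq 0$.

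The pull-back of $\mathcal{F}$ to the Stein space $\Omega^\flat$ has no higher cohomology. Hence $H^d(X,\mathcal{F})=H^d(\Gamma,\mathcal{F}(\Omega^\flat))$. Since $\Gamma$ has cohomological dimension at most $r$, we get $d\leqslant r$.
\end{proof}

We finally return to the projective varieties in which buildings are embedded in \cite{Be1,RTW1,RTW2}. An $H$-stable open neighborhood of such an embedded building contains the building in our sense.

\begin{Cor}\label{cor-open}
Let $Y$ be a smooth connected projective variety over $C$ with an action of $G\otimes_{k,\sigma}C$. Let $\Omega\subset Y^\an$ be a connected $H$-stable open subset on which $H$ acts properly and cocompactly, and which satisfies one of the assumptions of Theorem \ref{thm-main}. Then $G\simeq\SL_{r+1}$, and there is an equivariant morphism of varieties $q:Y\to\Pp^r$ such that $\Omega=q^{-1}(\Dr^r_\sigma)$.

No such $\Omega$ exists when $Y$ is the wonderful compactification of the adjoint group of $G$, with the action by left translations.
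\end{Cor}

\begin{proof}
Theorem \ref{thm-main} gives a proper equivariant morphism $\varphi$ from $\Omega$ onto a Drinfeld space. The corresponding embedding of $k$ is $\sigma$, since the other summands of $\g$ act trivially on $Y$. The morphism $\varphi$ is smooth, because $\g_\sigma$ spans the tangent spaces of $\Dr^r_\sigma$.

Let $z$ be a $C$-point of $\Dr^r_\sigma$, with stabilizer $P\subset G_C$. The fiber $Z=\varphi^{-1}(z)$ is compact and smooth, so it is a smooth algebraic subvariety of $Y$. It is stable under $\mathrm{Lie}(P)$, hence under $P$. Consider $Y'=G_C\times^PZ\subset\Pp^r\times Y$, with its projections $q$ to $\Pp^r$ and $m$ to $Y$. The map $m$ is \'etale along $Z$. By equivariance and properness, it is finite \'etale.

The points $x\in\Omega$ with $(\varphi(x),x)\in Y'$ form an $H$-stable closed analytic subset containing $Z$. Its ideal is stable under $\g_\sigma$, which spans the normal bundle of $Z$. The sections of this ideal thus vanish to infinite order along $Z$, and the subset is all of $\Omega$. We obtain a section $s$ of $m$ over $\Omega$.

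The set $s(\Omega)$ is open, and it is closed in $q^{-1}(\Dr^r_\sigma)$ because $\varphi$ is proper. It contains the fiber $q^{-1}(z)$, which meets every component of $q^{-1}(\Dr^r_\sigma)$. So $s(\Omega)=q^{-1}(\Dr^r_\sigma)$, and this set is dense in $Y'^{\an}$. As it is also closed in $m^{-1}(\Omega)$, the degree of $m$ is one. This proves the first assertion.

\medskip

Suppose that $Y$ is the wonderful compactification. The morphism $q$ is smooth, and its fibers are connected since $\Pp^r$ is simply connected. By Blanchard's lemma \cite[Proposition 4.2.1]{BSU}, the action of $G_C$ by right translations descends to $\Pp^r$. There it commutes with $\mathrm{PGL}_{r+1}$, so it is trivial. But right translations have a dense orbit in $Y$. Hence $q$ is constant, which is absurd.
\end{proof}

\noindent{\bf Further questions:} We do not know whether condition ($*$) can be dropped from the algebraic case when $r\geqslant 2$. It is used only in Lemma \ref{lem-form}. It is also natural to ask for a version of the theorem for semisimple groups, in which products of Drinfeld spaces should appear.

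Over a local field of positive characteristic, a continuous action need not give rise to vector fields, so our method does not apply. Finally, the theorem leads to the equivariant finite \'etale coverings of $\Dr^r_\sigma$ but does not classify them; the standard examples come from Drinfeld's tower.

\end{document}
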